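\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Arithmetic groups that are not diffuse]{Arithmetic groups of higher rational rank are not diffuse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
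In \cite{KR}, Kionke and Raimbault proved that lattices in $\operatorname{SO}(n,1)$, $\operatorname{SU}(n,1)$ and $\Sp(n,1)$ are virtually diffuse. We show that this fails in higher rank. No finite index subgroup of $\SL_3(\Z)$ is diffuse, and neither is any irreducible arithmetic group of $\Q$--rank at least two. We prove the same for finite index subgroups of $\SL_2(\Z[1/p])$ and of certain lattices of $\Q$--rank one. In particular, a finitely generated linear group in characteristic zero need not be virtually diffuse.

This strengthens Witte's theorem that arithmetic groups of higher $\Q$--rank are not left-orderable. The proof shows that a congruence subgroup can be the convex hull, with respect to cosets of cyclic subgroups, of a finite set.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a subset of a group $\Gamma$. A point $a\in A$ is \emph{extremal} if there is no $g\neq 1$ for which both $ga$ and $g^{-1}a$ lie in $A$. A \emph{ravel} is a nonempty finite set with no extremal point, and $\Gamma$ is \emph{diffuse} if it contains no ravel. Diffuse groups were introduced by Bowditch \cite{Bowditch}. Linnell and Witte Morris \cite{LM} showed that his definition is equivalent to this one, and also to the existence of a locally invariant order on $\Gamma$.

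The group $\Gamma$ has \emph{unique products} if for all nonempty finite $A,B\subseteq\Gamma$ some element can be written in exactly one way as $ab$ with $a\in A$ and $b\in B$. There are implications
\[
\text{left-orderable}\implies\text{diffuse}\implies\text{unique products}\implies\text{torsion-free}.
\]
Groups with unique products satisfy Kaplansky's unit and zero divisor conjectures, and diffuseness is the main geometric method for establishing unique products.

Many groups become diffuse on passing to a finite index subgroup. Bowditch showed that closed hyperbolic manifolds of large injectivity radius have diffuse fundamental groups. Kionke and Raimbault \cite{KR} showed that all lattices in $\operatorname{SO}(n,1)$, $\operatorname{SU}(n,1)$ and $\Sp(n,1)$ are virtually diffuse, so property (T) is no obstruction. To our knowledge it has remained open whether higher rank lattices, such as $\SL_3(\Z)$, are virtually diffuse, and even whether Selberg's lemma holds with ``diffuse'' in place of ``torsion-free''.

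\subsection{Main results}
For a finite, possibly empty, set of primes $S$, write $\Z_S=\Z[1/p\mid p\in S]$. If $\mathbf G$ is a linear algebraic group over $\Q$, an \emph{$S$--arithmetic subgroup} is a subgroup of $\mathbf G(\Q)$ commensurable with $\mathbf G(\Z_S)$.

\begin{thmA}\label{t:main}
Let $\mathbf G$ be a connected almost $\Q$--simple algebraic group of $\Q$--rank $r\ge1$, and let $S$ be a finite set of primes with $r+|S|\ge2$. Then no $S$--arithmetic subgroup of $\mathbf G$ is diffuse.
\end{thmA}

Since $\SL_2(\Z)$ is virtually free, this has the following consequence.

\begin{corA}\label{c:SLn}
Let $n\ge2$ and $N\ge1$. Then $\SL_n(\Z[1/N])$ is virtually diffuse if and only if $n=2$ and $N=1$.
\end{corA}

Thus the strengthening of Selberg's lemma fails already for subgroups of $\SL_2(\Q)$. We deduce Theorem~\ref{t:main} from a stronger statement about a few groups of small rank.

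\begin{definition}\label{d:convex}
A subset $C$ of a group $\Gamma$ is \emph{convex} if, whenever $x,g\in\Gamma$ and $n\ge1$ satisfy $x,g^nx\in C$, we have $g^jx\in C$ for all $0\le j\le n$. The \emph{convex hull} $\Hull_\Gamma(X)$ is the intersection of the convex subsets of $\Gamma$ containing $X$.
\end{definition}

Recall that a \emph{Salem number} is a real algebraic integer $\lambda>1$ whose other conjugates have modulus at most $1$, with equality for at least one of them.

\begin{thmA}\label{t:hull}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $\SL_3(\Z)$;
\item $\Sp_4(\Z)$;
\item $\SL_2(\Z[1/p])$, where $p$ is prime;
\item $\SL_2(\mathcal O_K)$, where $K=\Q(\lambda)$ and $\lambda$ is a Salem number.
\end{enumerate}
If $\Gamma$ has finite index in $G$, then $\Gamma=\Hull_\Gamma(F)$ for some finite $F\subseteq\Gamma$. Consequently $\Gamma$ is not diffuse.
\end{thmA}

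The groups in the last item are irreducible lattices of $\Q$--rank one in $\SL_2(\R)^2\times\SL_2(\C)^k$. They are not needed for Theorem~\ref{t:main}, and they show that its rank hypothesis is not a necessary condition.

\subsection{Relationship to earlier work}
Witte \cite{Witte} proved that arithmetic groups of $\Q$--rank at least two are not left-orderable. Lifschitz and Witte Morris \cite{LifM} did the same for finite index subgroups of $\SL_2(\Z[1/p])$ and of $\SL_2(\mathcal O_K)$ when $\mathcal O_K$ has infinitely many units. Deroin and Hurtado \cite{DH} treated all irreducible lattices in higher rank semisimple Lie groups with finite center. These results do not decide diffuseness, since a diffuse group need not be left-orderable, as Dunfield showed in the appendix to \cite{KR}.

Individual torsion-free lattices were known not to be diffuse. Examples are the fundamental group of the Weeks manifold \cite{KR} and an $\widetilde A_2$ lattice in which Gardam showed that unique products fail (see \cite{MS}). These results exhibit particular finite sets, and give no information about deep finite index subgroups.

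Kionke and Raimbault asked whether every finitely generated, residually finite, torsion-free group is virtually diffuse. Counterexamples were recently given by Ng \cite{Ng} and by Bengi and Wise \cite{BW}. The groups of Bengi and Wise do not even virtually have unique products, but they are not linear, and \cite[Problem 1.4]{BW} asks whether finitely generated linear groups virtually have unique products. Theorem~\ref{t:main} settles the corresponding question about diffuseness in characteristic zero. We do not settle the question about unique products; see Corollary~\ref{c:dichotomy}.

\subsection{Our strategy}
Call a subset of $\Gamma$ \emph{enclosed} if it lies in the convex hull of a finite set. A product of enclosed sets is enclosed. The groups in Theorem~\ref{t:hull} are boundedly generated by root subgroups, so it is enough to enclose the intersections of those subgroups with $\Gamma$. This use of bounded generation follows \cite{LifM}, where the role of enclosed sets is played by sets with bounded orbits on the line.

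The new ingredient is a way to enclose an infinite unipotent group. In a semidirect product $\Z^d\rtimes H$, taking midpoints with a fixed point transports one coset of $\Z^d$ to another by a partially defined affine map. Its linear part is $(1+h)^{-1}$ for some $h\in H$. If $h$ is unipotent, all eigenvalues of this matrix equal $1/2$. Nevertheless, the composition of four such maps around a closed cycle of cosets can have an eigenvalue of modulus greater than $1$. Going repeatedly around this cycle produces infinitely many points in the hull of a finite set. Unbounded hulls of finite sets also occur, for a different notion of convexity, in the Heisenberg group \cite{MR}.

\subsection{Outline and conventions}
Section~\ref{s:hulls} contains the formal properties of enclosed sets and the construction of ravels from them. In Section~\ref{s:abelian} we study enclosed subsets of free abelian subgroups and construct the expanding cycles. Theorem~\ref{t:hull} is proved in Section~\ref{s:hullproof}, and Theorem~\ref{t:main} in Section~\ref{s:mainproof}. Section~\ref{s:appl} gives two applications.

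We call $gx$ a \emph{midpoint} of $x$ and $g^2x$. We omit the subscript from $\Hull_\Gamma$ when the ambient group is clear.

\section{Enclosed sets}\label{s:hulls}

\begin{definition}
A set $X\subseteq\Gamma$ is \emph{enclosed in $\Gamma$} if $X\subseteq\Hull_\Gamma(F)$ for some finite $F\subseteq\Gamma$.
\end{definition}

\begin{lemma}\label{l:closure}
Finite sets are enclosed. The collection of sets enclosed in $\Gamma$ is closed under taking subsets, finite unions, convex hulls, inverses, images under automorphisms of $\Gamma$, and products. A set enclosed in a subgroup $\Lambda\le\Gamma$ is enclosed in $\Gamma$.
\end{lemma}

\begin{proof}
The assertions about finite sets, subsets, unions and hulls are immediate. Automorphisms and right translations preserve convexity. So do left translations and inversion, because
\[
h\,g^jx=(hgh^{-1})^j\,hx
\quad\text{and}\quad
(g^jx)^{-1}=(x^{-1}g^{-1}x)^j\,x^{-1}.
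\]
All of these bijections therefore commute with $\Hull$, and preserve enclosed sets.

For products, it suffices to show that $\Hull(X)\Hull(Y)\subseteq\Hull(XY)$. For $x\in X$ we have $x\Hull(Y)=\Hull(xY)\subseteq\Hull(XY)$. Hence for every $y\in\Hull(Y)$ we have $Xy\subseteq\Hull(XY)$, and so $\Hull(X)y=\Hull(Xy)\subseteq\Hull(XY)$.

Finally, a convex subset of $\Gamma$ meets $\Lambda$ in a convex subset of $\Lambda$. Thus $\Hull_\Lambda(X)\subseteq\Hull_\Gamma(X)$ for all $X\subseteq\Lambda$.
\end{proof}

We use Lemma~\ref{l:closure} from now on without comment. The next result connects enclosed sets to diffuseness.

\begin{proposition}\label{p:ravel}
If a nontrivial group $\Gamma$ is enclosed in itself, then $\Gamma$ contains a ravel.
\end{proposition}

\begin{proof}
Let $\Gamma=\Hull(F)$ with $F$ finite. Note that $F$ is nonempty. Let $\mathcal A$ be the collection of finite sets $A\supseteq F$ such that every extremal point of $A$ lies in $F$. Then $F\in\mathcal A$. A point which is not extremal in a set is not extremal in any larger set, so $\mathcal A$ is closed under finite unions.

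We claim that $\bigcup\mathcal A$ is convex. Suppose it contains $x$ and $g^nx$, where we may assume $g\ne1$. Both points lie in a single $A\in\mathcal A$. Put $A'=A\cup\{g^jx\mid 0<j<n\}$. For $0<j<n$ the set $A'$ contains $g^{j-1}x$ and $g^{j+1}x$, so $g^jx$ is not extremal in $A'$. Hence $A'\in\mathcal A$, which proves the claim.

It follows that $\bigcup\mathcal A=\Gamma$. Fix any $g\neq1$, and choose $A\in\mathcal A$ containing the finite set $gF\cup g^{-1}F$. No point of $F$ is extremal in $A$, so $A$ is a ravel.
\end{proof}

\begin{lemma}\label{l:bg}
Suppose that $G=U_1U_2\cdots U_k$ for subgroups $U_i\le G$, and let $\Gamma\unlhd G$ have finite index. If each $U_i\cap\Gamma$ is enclosed in $\Gamma$, then $\Gamma$ is enclosed in itself.
\end{lemma}

\begin{proof}
Write $U_i=T_i(U_i\cap\Gamma)$ with $T_i$ finite. Any $\gamma\in\Gamma$ has the form $t_1u_1\cdots t_ku_k$ with $t_i\in T_i$ and $u_i\in U_i\cap\Gamma$. Setting $s_i=t_1\cdots t_i$, we obtain
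\[
\gamma=(s_1u_1s_1^{-1})\cdots(s_ku_ks_k^{-1})\,s_k .
\]
In particular $s_k\in\Gamma$. Conjugation by $s_i$ is an automorphism of $\Gamma$, so $s_i(U_i\cap\Gamma)s_i^{-1}$ is enclosed. There are only finitely many tuples $(s_1,\dots,s_k)$, so $\Gamma$ is a finite union of finite products of enclosed sets.
\end{proof}

\section{Enclosed directions in abelian subgroups}\label{s:abelian}

In this section $\Gamma$ is a group and $V\cong\Z^d$ is a subgroup, with $d\ge1$. ``Enclosed'' always means enclosed in $\Gamma$. We write $V$ additively, and write $t_v$ when $v\in V$ is multiplied with other elements of $\Gamma$. We fix a basis of $V$ and give $V_\R=V\otimes\R$ the associated supremum norm.

\subsection{The subspace of enclosed directions}

\begin{definition}
Let $L(V)$ be the set of $\xi\in V_\R$ such that $\R\xi$ lies in a bounded neighborhood of some enclosed subset of $V$.
\end{definition}

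\begin{lemma}\label{l:L}
The set $L(V)$ has the following properties.
\begin{enumerate}
\item\label{L:sub} It is a linear subspace, invariant under every automorphism of $\Gamma$ that preserves $V$.
\item\label{L:nbhd} For each $c\ge0$, the set of points of $V$ within distance $c$ of $L(V)$ is enclosed.
\item\label{L:limit} Suppose $D\subseteq V$ is enclosed, and $z_n\in D$ satisfy $|z_n|\to\infty$ and $z_n/|z_n|\to\xi$. Then $\xi\in L(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\R\xi_i$ lies in a bounded neighborhood of an enclosed set $E_i\subseteq V$ for $1\le i\le k$. Then the span of the $\xi_i$ lies in a bounded neighborhood of the enclosed set $E=E_1+\dots+E_k$. So $L(V)$ is a subspace, and its invariance is clear. If the $\xi_i$ form a basis of $L(V)$, the set in \eqref{L:nbhd} is contained in the sum of $E$ and a finite set, and is therefore enclosed.

For \eqref{L:limit}, let $P=\{0,1\}^d\subseteq V$, and let
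\[
C=\Hull_V\big((D\cup\{0\})+P\big).
\]
This set is enclosed. We claim that for each $z\in D$ and each dyadic rational $s\in[0,1)$ there is $y\in C$ with $|y-sz|\le1$. We induct on the denominator of $s$, taking $y=0$ when $s=0$. If $s\ne0$, write $s=(s'+\epsilon)/2$, where $\epsilon\in\{0,1\}$ and $s'\in[0,1)$ has smaller denominator. Take $y'\in C$ with $|y'-s'z|\le1$, and choose $e\in P$ so that $y'+\epsilon z+e\in2V$. Then
\[
y=\tfrac12(y'+\epsilon z+e)
\]
is a midpoint in $V$ of the two points $y'$ and $\epsilon z+e$ of $C$. So $y\in C$, and $|y-sz|\le\frac12(|y'-s'z|+|e|)\le1$. This proves the claim.

For $t\ge0$, the point $t\xi$ is the limit of $(t/|z_n|)z_n$, and $t/|z_n|<1$ for large $n$. By the claim, $t\xi$ is within distance $2$ of $C$. Hence $\R\xi$ lies in the $2$--neighborhood of the enclosed set $C\cup(-C)$.
\end{proof}

\subsection{Expanding cycles}
Let $H\le\Gamma$ normalize $V$, and let $\rho\colon H\to\operatorname{GL}(V)$ be the conjugation action, so that $ht_vh^{-1}=t_{\rho(h)v}$.

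\begin{definition}
An \emph{expanding cycle} for $\rho$ is a tuple $(h_1,\dots,h_k)$ in $H$ with $h_1\cdots h_k=1$ such that
\[
T=(1+\rho(h_1))\cdots(1+\rho(h_k))
\]
is invertible on $V_\R$ and $T^{-1}$ has a complex eigenvalue of modulus greater than $1$.
\end{definition}

\begin{proposition}\label{p:cycle}
If $\rho$ has an expanding cycle, then $L(V)\ne0$.
\end{proposition}

\begin{proof}
Let $h,x\in H$ and $r,w\in V$, and put $g=t_{w-\rho(h)r}\,h$. Then
\begin{equation}\label{e:mid}
g\cdot t_rh^{-1}x=t_wx,
\qquad
g\cdot t_wx=t_{(1+\rho(h))w-\rho(h)r}\,hx .
\end{equation}
Thus $t_wx$ is a midpoint of $t_rh^{-1}x$ and $t_zhx$ whenever $(1+\rho(h))w=z+\rho(h)r$.

Let $(h_1,\dots,h_k)$ be an expanding cycle, and write $A_i=1+\rho(h_i)$. Each $A_i$ is invertible on $V_\R$, so $A_iV$ has finite index in $V$. Choose a finite set $R_i\subseteq V$ such that $\rho(h_i)R_i$ meets every coset of $A_iV$. Define $x_0=1$ and $x_i=h_i^{-1}x_{i-1}$, so that $x_k=1$. Consider the finite set
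\[
F=\{t_rh_i^{-1}x_i\mid 1\le i\le k,\ r\in R_i\}.
\]

Let $C$ be any convex set containing $F$, and suppose $t_zx_{i-1}\in C$. Choose $r\in R_i$ with $z+\rho(h_i)r\in A_iV$, and let $w=A_i^{-1}(z+\rho(h_i)r)$. Since $x_{i-1}=h_ix_i$, equation \eqref{e:mid} gives $t_wx_i\in C$. Doing this for $i=1,\dots,k$ in turn, we find that
\begin{equation}\label{e:return}
t_z\in C\implies t_{z'}\in C\ \text{ for some }z'\in V\cap(T^{-1}z+E),
\end{equation}
where $E$ is the finite set $\sum_{i=1}^kA_k^{-1}\cdots A_i^{-1}\rho(h_i)R_i\subseteq V_\R$. Note that $E$ depends on neither $z$ nor $C$.

Choose $\mu\in\C$ with $|\mu|>1$ and a nonzero $\R$--linear map $\varphi\colon V_\R\to\C$ with $\varphi\circ T^{-1}=\mu\varphi$. Set
\[
\kappa=\frac{\max_{e\in E}|\varphi(e)|}{|\mu|-1},
\]
and choose $z_0\in V$ with $|\varphi(z_0)|>\kappa$. Let $C=\Hull(F\cup\{t_{z_0}\})$. Iterating \eqref{e:return} gives a sequence $z_0,z_1,\dots$ in $V$ with $t_{z_n}\in C$ and
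\[
|\varphi(z_{n+1})|-\kappa\ \ge\ |\mu|\,\big(|\varphi(z_n)|-\kappa\big).
\]
So $\{z_n\}$ is enclosed and $|z_n|\to\infty$. A subsequence of $z_n/|z_n|$ converges to a unit vector, which lies in $L(V)$ by Lemma~\ref{l:L}.\eqref{L:limit}.
\end{proof}

We now find expanding cycles arbitrarily deep in $\SL_2(\Z)$.

\begin{lemma}\label{l:fourcycle}
Let $\rho$ be the standard representation of $\SL_2(\Z)$ or its symmetric square, and let
\[
a=\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad
b=\begin{pmatrix}1&0\\m&1\end{pmatrix}.
\]
For all sufficiently large integers $m$, the tuple $(a,\,b,\,a^{-1},\,ab^{-1}a^{-1})$ is an expanding cycle for $\rho$.
\end{lemma}

\begin{proof}
The product of the four elements is $1$. Let $d\in\{2,3\}$ be the dimension of $\rho$. The four elements are unipotent, so $\det T=2^{4d}$. If every eigenvalue of $T$ had modulus at least $1$, then each would have modulus at most $2^{4d}$, giving $|\tr T|\le d\,2^{4d}$. It therefore suffices to show that $\tr T\to\infty$ as $m\to\infty$.

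For the standard representation, let $\alpha$ and $\beta$ be the matrices obtained from $a$ and $b$ by replacing $m$ with $m/2$. Then $a=\alpha^2$, $1+a^{\pm1}=2\alpha^{\pm1}$ and $1+b^{\pm1}=2\beta^{\pm1}$. So $T=16\,\alpha\beta\alpha\beta^{-1}\alpha^{-2}$, and
\[
\tr T=16\tr(\alpha^{-1}\beta\alpha\beta^{-1})=16\big(2+(m/2)^4\big)=32+m^4 .
\]

For the symmetric square, $\tr\rho(h)=(\tr h)^2-1\ge-1$ for all $h\in\SL_2(\Z)$. Expanding the product writes $T$ as a sum of sixteen matrices $\rho(h)$, one of which is $\rho(ab)$. Since $\tr(ab)=2+m^2$, we get $\tr T\ge(2+m^2)^2-16$.
\end{proof}

\section{Proof of Theorem~\ref{t:hull}}\label{s:hullproof}

By a \emph{root subgroup} of $\SL_n(R)$ we mean one of the groups of elementary matrices $\{I+sE_{ij}\mid s\in R\}$, where $i\ne j$. The root subgroups of $\Sp_4(\Z)$ are the eight standard ones, four for long roots and four for short roots. We need the following bounded generation results.

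\begin{theorem}\label{t:bg}
For each group $G$ in Theorem~\ref{t:hull} there is a number $k$ such that every element of $G$ is a product of at most $k$ elements of root subgroups.
\end{theorem}

This is due to Carter and Keller \cite{CK} for $\SL_3(\Z)$, and is contained in the work of Tavgen' \cite{Tavgen} for $\Sp_4(\Z)$. For $\SL_2(R)$, with $R$ a ring of $S$--integers in a number field having infinitely many units, it is due to Carter, Keller and Paige (see \cite{CKP}). Morgan, Rapinchuk and Sury \cite{MRS} show that $k=9$ suffices in that case.

Let $\Gamma$ have finite index in $G$. By Proposition~\ref{p:ravel} we need only show that $\Gamma$ is enclosed in itself. Since $\Gamma$ is a finite union of cosets of its normal core, we may assume $\Gamma\unlhd G$. By Theorem~\ref{t:bg} and Lemma~\ref{l:bg}, it then suffices to prove the following.
\begin{equation}\label{e:goal}\tag{$*$}
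\text{For each root subgroup $U\le G$, the set $U\cap\Gamma$ is enclosed in $\Gamma$.}
\end{equation}
The group $G$ acts on $\Gamma$ by automorphisms, and root subgroups for roots of the same length are conjugate in $G$. So it is enough to check \eqref{e:goal} for one root of each length.

For the rest of this section $m$ is a positive multiple of $[G:\Gamma]$, large enough for Lemma~\ref{l:fourcycle} to apply. Every $m$th power in $G$ lies in $\Gamma$.

\subsection{The groups $\SL_3(\Z)$ and $\Sp_4(\Z)$}
In the two cases, consider respectively the subgroups
\[
W=\left\{\begin{pmatrix}I_2&v\\0&1\end{pmatrix}\ \middle|\ v\in\Z^2\right\},
\quad
W=\left\{\begin{pmatrix}I_2&B\\0&I_2\end{pmatrix}\ \middle|\ B=B^{\mathsf T}\in M_2(\Z)\right\}.
\]
Embed $\SL_2(\Z)$ in $G$ by $h\mapsto\operatorname{diag}(h,1)$ in the first case and by $h\mapsto\operatorname{diag}(h,(h^{\mathsf T})^{-1})$ in the second. It normalizes $W$, acting by $v\mapsto hv$ or by $B\mapsto hBh^{\mathsf T}$. These are the standard representation and its symmetric square. Both are irreducible over $\R$, as $\SL_2(\Z)$ is Zariski dense in $\SL_2$.

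Let $V=W\cap\Gamma$, which has finite index in $W$ and is normalized by $\SL_2(\Z)$. The matrices $a$ and $b$ of Lemma~\ref{l:fourcycle} are $m$th powers, so $H=\langle a,b\rangle$ is contained in $\Gamma$. By Lemma~\ref{l:fourcycle} and Proposition~\ref{p:cycle}, $L(V)\neq0$. By Lemma~\ref{l:L}.\eqref{L:sub} and irreducibility, $L(V)=V_\R$. So $V$ is enclosed, by Lemma~\ref{l:L}.\eqref{L:nbhd}.

In $\SL_3(\Z)$ the group $W$ contains a root subgroup. In $\Sp_4(\Z)$ it contains a long root subgroup, given by $B\in\Z E_{11}$, and a short one, given by $B\in\Z(E_{12}+E_{21})$. This proves \eqref{e:goal} in both cases.

\subsection{An identity in $\SL_2$}
Now let $G=\SL_2(R)$, where $R$ is $\Z[1/p]$ or $\mathcal O_K$. Write
\[
x(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
y(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
The groups $x(mR)$ and $y(mR)$ are contained in $\Gamma$, and have finite index in $x(R)$ and $y(R)$. To prove \eqref{e:goal} it is therefore enough to enclose either one of them.

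Let $\mathcal U$ be the group of units $q\in R^\times$ with $q\equiv1\pmod{m^2R}$. It has finite index in $R^\times$. For $q\in\mathcal U$ put
\[
r_q=\frac{q^{-1}-1}{m},\qquad s_q=2q^{-1}r_q .
\]
Both of these lie in $mR$.

\begin{lemma}\label{l:square}
Let $\mathcal Q\subseteq\mathcal U$. If $X=\{x(r_q),x(s_q)\mid q\in\mathcal Q\}$ is enclosed in $\Gamma$, then so is $\{y(mq)\mid q\in\mathcal Q\}$.
\end{lemma}

\begin{proof}
Using $1+mr_q=q^{-1}$, we compute
\[
y(mq)\,x(s_q)\,y(mq)
=\begin{pmatrix}2q^{-1}-1&s_q\\2m&2q^{-1}-1\end{pmatrix}
=x(r_q)\,y(2m)\,x(r_q).
\]
Let $u_q=y(mq)x(s_q)\in\Gamma$. Then $u_q^2=x(r_q)\,y(2m)\,x(r_q)\,x(s_q)$ lies in the enclosed set $Y=X\,y(2m)\,XX$. Since $u_q$ is a midpoint of $1$ and $u_q^2$, we have
\[
y(mq)=u_q\,x(s_q)^{-1}\in\Hull(Y\cup\{1\})\,X^{-1}
\]
for all $q\in\mathcal Q$. The set on the right is enclosed.
\end{proof}

\subsection{The group $\SL_2(\Z[1/p])$}
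Let $M$ be a positive integer multiple of $m$. For each $j\ge0$, the points $x(-M)$ and $x(M)$ differ by a positive power of $x(m/p^j)\in\Gamma$. Definition~\ref{d:convex} therefore gives
\begin{equation}\label{e:interval}
\{x(s)\mid s\in mR,\ |s|\le M\}\subseteq\Hull\{x(-M),x(M)\},
\end{equation}
and the same holds with $y$ in place of $x$.

Let $\mathcal Q$ be the set of positive powers of $p$ lying in $\mathcal U$. It is infinite. For $q\in\mathcal Q$ we have $|r_q|\le1$ and $|s_q|\le2$, so the hypothesis of Lemma~\ref{l:square} holds by \eqref{e:interval}. Hence $\{y(\pm mq)\mid q\in\mathcal Q\}$ is enclosed. By the version of \eqref{e:interval} for $y$, the hull of this set contains $y(mR)$. This proves \eqref{e:goal}.

\subsection{The group $\SL_2(\mathcal O_K)$}
We use three standard facts about a Salem number $\lambda$. It is a unit. Its conjugates of modulus $1$ are not roots of unity. Finally $\Q(\lambda^2)=K$, because $\lambda$ has no other conjugate of the same modulus.

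Let $V=x(mR)$ and identify it with $mR$. Then
\[
V_\R=K\otimes_\Q\R=\prod_vK_v,
\]
where $v$ ranges over the archimedean places of $K$. Conjugation by $\operatorname{diag}(\lambda,\lambda^{-1})$ acts on $V$ as multiplication by $\lambda^2$, which generates $K\otimes_\Q\R$ as an $\R$--algebra. By Lemma~\ref{l:L}.\eqref{L:sub}, $L(V)$ is an ideal, and so it is a product of some of the factors $K_v$.

We first show that some factor occurs. Let $\sigma\colon K\to\C$ be an embedding with $|\sigma(\lambda)|=1$. The powers of $\sigma(\lambda)^{2m}$ are dense in the unit circle, so there is a positive multiple $n$ of $m$ with $|1+\sigma(\lambda)^{2n}|<1$. Let $h=\operatorname{diag}(\lambda^n,\lambda^{-n})\in\Gamma$. For the pair $(h,h^{-1})$, the operator $T$ is multiplication by the nonzero element $(1+\lambda^{2n})(1+\lambda^{-2n})$ of $K$. One of its eigenvalues is $|1+\sigma(\lambda)^{2n}|^2<1$. So $(h,h^{-1})$ is an expanding cycle, and Proposition~\ref{p:cycle} gives a place $v$ with $K_v\subseteq L(V)$.

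Let $w\ne v$ be another archimedean place. By Dirichlet's unit theorem, the logarithmic image of $\mathcal U$ is a cocompact lattice in the hyperplane defined by the product formula. So there is a sequence $q_i\in\mathcal U$ with $|q_i|_w\to\infty$ and $|q_i|_v\to0$, such that $q_i$ and $q_i^{-1}$ are bounded at every other archimedean place. The elements $r_{q_i}$ and $s_{q_i}$ are then bounded at every archimedean place except $v$, and thus lie within bounded distance of $K_v\subseteq L(V)$. By Lemma~\ref{l:L}.\eqref{L:nbhd} and Lemma~\ref{l:square}, the set $\{y(mq_i)\}$ is enclosed. Conjugating by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and inverting, we see that $\{x(mq_i)\}$ is enclosed.

The sequence $mq_i$ tends to infinity in $V_\R$, and its limit directions lie in $K_w$. By Lemma~\ref{l:L}.\eqref{L:limit}, the ideal $L(V)$ meets $K_w$ nontrivially, and so contains it. Since $w$ was arbitrary, $L(V)=V_\R$, and $V$ is enclosed by Lemma~\ref{l:L}.\eqref{L:nbhd}. This proves \eqref{e:goal} in the last case, and with it Theorem~\ref{t:hull}.\qed

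\section{Proof of Theorem~\ref{t:main}}\label{s:mainproof}

A ravel in a subgroup is a ravel in the whole group. We may therefore reduce to split groups of small rank, as in \cite{Witte}. We use the following consequence of a theorem of Borel and Tits.

\begin{theorem}[{\cite[Th\'eor\`eme 7.2]{BT}}]\label{t:BT}
Let $\mathbf G$ be a connected semisimple $\Q$--group. Then $\mathbf G$ contains a connected $\Q$--split semisimple subgroup whose root system consists of the relative roots $\alpha$ of $\mathbf G$ for which $2\alpha$ is not a relative root.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Gamma$ be an $S$--arithmetic subgroup of $\mathbf G$. Since $\mathbf G$ is almost $\Q$--simple, the root system in Theorem~\ref{t:BT} is irreducible of rank $r$.

If $r\ge2$, this root system has a closed subsystem of type $A_2$ or $B_2$. In type $G_2$ we take the long roots, and otherwise we take the subsystem spanned by two adjacent simple roots. So there is a $\Q$--morphism $f\colon\mathbf H\to\mathbf G$ with finite kernel, where $\mathbf H$ is $\SL_3$ or $\Sp_4$. In this case put $G=\mathbf H(\Z)$.

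If $r=1$, there is such a morphism with $\mathbf H=\SL_2$, and $S$ contains a prime $p$. In this case put $G=\SL_2(\Z[1/p])$.

In either case $G\le\mathbf H(\Z_S)$. A $\Q$--morphism carries a congruence subgroup of $\mathbf H(\Z_S)$ into $\mathbf G(\Z_S)$, so $f$ carries a finite index subgroup $G_0\le G$ into $\Gamma$. As $G$ is residually finite, we may shrink $G_0$ so that $f$ is injective on it. By Theorem~\ref{t:hull}, $G_0$ contains a ravel, and hence so does $\Gamma$.
\end{proof}

\section{Applications to congruence subgroups and unique products}\label{s:appl}

Craig and Linnell \cite{CL} study whether congruence subgroups of $\SL_n(\Z_\ell)$ have unique products. Such groups are never diffuse.

\begin{corollary}
Let $\ell$ be a prime, let $\Z_\ell$ be the ring of $\ell$--adic integers, and let $n\ge2$. No open subgroup of $\SL_n(\Z_\ell)$ is diffuse.
\end{corollary}

\begin{proof}
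For a prime $p\ne\ell$, the group $\SL_n(\Z_\ell)$ contains $\SL_2(\Z[1/p])$. An open subgroup meets the latter in a finite index subgroup, to which Theorem~\ref{t:hull} applies.
\end{proof}

Theorem~\ref{t:hull} also links the problem of Bengi and Wise to the question, raised in \cite{Bowditch}, of whether unique products imply diffuseness.

\begin{corollary}\label{c:dichotomy}
Either no finite index subgroup of $\SL_3(\Z)$ has unique products, or there is a finitely presented linear group which has unique products and is not diffuse.
\end{corollary}

\begin{remark}
We do not know which alternative holds. Our arguments also need unipotent elements, so they do not decide whether cocompact higher rank lattices are virtually diffuse. Among non-uniform lattices, they leave open the case of $\SL_2(\Z[\sqrt2])$.
\end{remark}

\end{document}
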